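\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Minimal log discrepancy and degenerating annuli}
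\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be an element of the local fundamental group of an $n$-dimensional klt singularity. We prove that the minimal log discrepancies of the sectors of $g$ and $g^{-1}$ add up to at most $n$ plus the dimension of the fixed locus of $g$. For an isolated singularity, the bound $n$ for the minimal log discrepancy therefore drops to $n/2$ as soon as the link is not simply connected. We also determine all values greater than $(n-1)/2$ taken by isolated klt singularities, together with the corresponding Cartier indices.
\end{abstract}

\maketitle

\section{Introduction and main result}

The minimal log discrepancy (mld) is the invariant of singularities through which Shokurov proposed to prove the termination of flips. The most basic of his predictions is that $\mld(o,X)\le n$ at a closed point of an $n$-dimensional variety. Li and Zhou \cite{LZ25} proved this for isolated Fano cone singularities. More recently, proofs of the lower semicontinuity conjecture, which implies the bound in general, have appeared in preprints of Landi \cite{Lan26} and Liu \cite{Liu26} (see also \cite{GNS26}). In this paper we prove, without using those results, a stronger inequality that holds for every klt singularity and takes its topology into account.

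We work over $\bC$. Let $(X,\Delta)$ be a klt pair, with $\Delta$ an effective $\bQ$-divisor and log discrepancy function $A$. Let $\pi:(\widetilde X,\tilde o)\to(X,o)$ be a finite Galois cover of normal germs at closed points that is \'etale in codimension one, and let $G$ be its group. A small positive loop around a prime divisor $E$ over $X$ has a monodromy $g_E\in G$, defined up to conjugation. For $g\in G$ set
\[
\mld_g=\inf\{kA(E):\ E\text{ has center }o,\ k\in\bZ_{>0},\ g_E^k\text{ is conjugate to }g\}.
\]
Thus $\mld(o;X,\Delta)=\min_g\mld_g$.

\begin{thm}\label{thm-main}
Let $n=\dim X$. For every $g\in G$,
\[
\mld_g+\mld_{g^{-1}}\le n+\dim_{\tilde o}\widetilde X^g .
\]
\end{thm}

\begin{rem}
The trivial cover gives $\mld(o;X,\Delta)\le n$. For a quotient singularity $\bC^n/G$ one has $\mld_g=\age(g)+\dim(\bC^n)^g$, so equality holds for every $g$.
\end{rem}

For isolated singularities, cones or not, the theorem determines the whole upper half of the range of the mld.

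\begin{thm}\label{thm-isolated}
Let $o\in X$ be a smooth point or an isolated klt singularity of dimension $n\ge2$, and let $m$ be the Cartier index of $K_X$ at $o$.
\begin{enumerate}
\item If the link is not simply connected, then $\mld(o,X)\le n/2$.
\item If $\cO_{X,o}$ is not factorial, then $\mld(o,X)\le\lceil n/2\rceil$.
\item Suppose that $m>1$ and $\mld(o,X)>\frac{n-1}2$. If $n$ is odd, then $\mld(o,X)=\frac{n-1}2+\frac1m$. If $n$ is even, then $m$ is odd and $\mld(o,X)=\frac{n-1}2+\frac1{2m}$.
\end{enumerate}
The values of $\mld(o,X)$ greater than $\frac{n-1}2$ are exactly the integers in $(\frac{n-1}2,n]$ and the numbers in $(3)$. All these values, and the bounds in $(1)$ and $(2)$, are attained by isolated Fano cones.
\end{thm}

In particular, Shokurov's ascending chain condition and his index conjecture hold for isolated singularities in this range, in every dimension. For $n=3$, part (3) is Kawamata's theorem on terminal singularities \cite{Kaw93}. For cones over Fano manifolds, part (2) is in line with Wi\'sniewski's theorem that a Fano manifold of large pseudoindex has Picard number one \cite{Wis90}. Without the isolatedness assumption we have the following statement.

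\begin{thm}\label{thm-divisor}
Let $(X,\Delta)$ be a klt pair of dimension $n$. Let $D$ be a Weil divisor that is not Cartier at $o$, and let $s$ be the dimension at $o$ of its non-Cartier locus.
\begin{enumerate}
\item We have $\mld(o;X,\Delta)\le\frac{n+s+1}2$. If $D$ is $\bQ$-Cartier, then $\mld(o;X,\Delta)\le\frac{n+s}2$.
\item If $\Delta=0$ and $D=K_X$, then Theorem \ref{thm-isolated}$(3)$ holds with $n$ replaced by $n+s$.
\end{enumerate}
\end{thm}

For example, canonical singularities are Gorenstein in codimension two. So a canonical singularity of index $m>1$ with $\mld(o,X)>n-2$ has $\mld(o,X)=n-2+1/m$. The bounds in (1) are sharp, and klt cannot be weakened to log canonical (Examples \ref{ex-sharp} and \ref{ex-lc}).

Li and Zhou compare the mld with the dimension of a space of rational curves with one orbifold point on the base of the cone. We keep the idea of a dimension count, but apply it to holomorphic annuli in $X_{\reg}$ whose core has monodromy $g$. When such an annulus is pinched, the two branches of the limit give valuations in the sectors of $g$ and $g^{-1}$. The count combines the arc-theoretic meaning of log discrepancies \cite{EMY03} with a reduction to finite dimensions modeled on Drinfeld's \cite{Dri02}. To construct the annuli we need rational curves in the orbifold locus of a log Fano pair. We obtain them by induction on dimension, from Mori's bend-and-break \cite{Mor79} and the free curves of higher genus found by Jovinelly, Lehmann and Riedl \cite{JLR25}.

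\section{Proof of main results}

We may assume that $n\ge2$ and that $X$ is affine. By purity of the branch locus, $\pi$ is \'etale over $X_\reg$. Put $\Sigma=\Sing X\cup\Supp\Delta\cup\{o\}$. Fix a log resolution $\nu:\widehat X\to X$ that is an isomorphism over $X\setminus\Sigma$, such that $B=\sum B_i=\nu^{-1}(\Sigma)$ is a simple normal crossing (snc) divisor and $\nu^{-1}(o)$ is a union of components of $B$.

Let $\gamma$ be a holomorphic disc in $X$ with $\gamma(0)=o$ and $\gamma^{-1}(\Sigma)=\{0\}$, whose boundary has monodromy $g$. If its lift to $\widehat X$ meets $B_i$ with order $k_i$, set $A(\gamma)=\sum k_iA(B_i)$. Then
\begin{equation}\label{eq-arc}
\mld_g\le A(\gamma).
\end{equation}
Indeed, let $k=\gcd(k_i)$ and let $E$ be the toroidal divisor with weights $k_i/k$ along the stratum met by the lift. Its center is $o$, we have $kA(E)=A(\gamma)$, and $g_E^k$ is conjugate to $g$.

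Fix $r>0$. For $|\eps|<r^2/4$ let
\[
C_\eps=\{(u,v)\in\bC^2:\ uv=\eps,\ |u+v|\le r\}.
\]
This is an annulus if $\eps\ne0$, and $C_0$ consists of two discs meeting at a node $0$. Let $H$ be the Banach algebra of functions of $w=u+v$ that are continuous on $|w|\le r$ and holomorphic inside. The corresponding algebra of $C_\eps$ is $H_\eps=H\oplus Hu$, with $u^2=wu-\eps$. Its underlying Banach space does not depend on $\eps$. After embedding $X$ in $\bC^{n+c}$, we can therefore speak of convergence of maps $C_\eps\to X$ as $\eps$ varies.

\begin{defn}
A \emph{limit node of type $g$} is a map $f:C_0\to X$, for some $r>0$, such that $f(0)=o$, $f^{-1}(\Sigma)=\{0\}$, the $u$-branch has monodromy $g$, and $f$ is a limit of maps $f_i:C_{\eps_i}\to X_\reg$ with $0\ne\eps_i\to0$.
\end{defn}

The $v$-branch then has monodromy $g^{-1}$. A limit node remains one when $r$ is decreased.

\begin{prop}\label{prop-count}
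If a limit node of type $g$ exists, then $\mld_g+\mld_{g^{-1}}\le n+s$, where $s=\dim_{\tilde o}\widetilde X^g$.
\end{prop}

\begin{proof}
Among the limit nodes of type $g$, choose $f_0=\lim f_i$ that minimizes the sum of the orders of the ideal $I_\Sigma$ on the two branches. Choose $h\in I_\Sigma$ realizing both orders.

Take general linear coordinates $(x,y)\in\bC^n\times\bC^c$ and write $f_0=(x_0,y_0)$. Choose polynomials $F=(F_1,\dots,F_c)$ vanishing on $X$ such that $\delta=\det F_y$ is not identically zero on either branch. Where $\delta\ne0$, the variety $X$ is smooth, it agrees locally with $\{F=0\}$, and $x$ is \'etale on it. Let $\sigma$ generate $\cO(e(K_X+\Delta))$ near $o$, and write
\[
(dx_1\wedge\dots\wedge dx_n)^{\otimes e}=J\sigma .
\]
The function $J$ is regular. On $X_\reg$ its divisor is $e(\mathrm{Ram}(x)+\Delta)$.

Decrease $r$ so that $h$, $\delta$ and $J$ have no zeros along $f_0$ away from the node. Let $d$ and $e\rho$ be the total numbers of zeros of $\delta$ and $J$ on the two branches. By the argument principle these numbers are the same for all nearby maps $C_\eps\to X$, where for $\eps=0$ we count on the normalization. Fix an integer $L>\max\{3d,\rho+s\}$ and put
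\[
P_L=\{a+bu:\ a,b\in\bC[w]^n\text{ of degree}<L\},\qquad\dim P_L=2nL.
\]

\emph{Step 1: a finite-dimensional space of curves.} Consider the equation $F(x_0+p,y)=0$ in $H_\eps^c$, for $(\eps,p,y)$ near $(0,0,y_0)$ with $p\in P_L$. Its $y$-derivative at the base point is injective. The image contains $w^dH_0^c$, so it is closed of finite codimension. By the implicit function theorem, the solutions are parametrized by an analytic germ $W\subset\bC\times P_L$, on which $y$ depends holomorphically. Each solution maps a neighborhood of $\partial C_\eps$ into $X$, and hence all of $C_\eps$. We regard the points of $W$ as maps to $X$.

\emph{Step 2: we may assume that $f_i\in W$.} Write $f_i=(x_i,y_i)$. The norm of $\delta(f_i)$ from $H_{\eps_i}$ to $H$ is a unit times a monic polynomial $q_i(w)$ of degree $d$, and $q_i\to w^d$. Hence $q_i/\delta(f_i)$ is a bounded sequence of elements of $H_{\eps_i}$, and there are bounded matrices $M_i$ with $M_iF_y(f_i)=q_i\,\mathrm{Id}$. Weierstrass division gives
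\[
x_i-x_0=p_i+q_i^3\xi_i,\qquad p_i\in P_L,\quad p_i\to0,\quad\xi_i\to0 .
\]
By Taylor expansion,
\[
M_iF(x_i-q_i^3\xi_i,\ y_i+q_i^2\theta)=q_i^3\bigl(\theta-M_iF_x(f_i)\xi_i+Q_i(\xi_i,\theta)\bigr),
\]
where $Q_i$ is a polynomial with bounded coefficients and no terms of degree less than two. By the contraction principle, the right side vanishes for some $\theta_i\to0$. This gives points $f_i'=(x_0+p_i,\,y_i+q_i^2\theta_i)$ of $W$ converging to $f_0$.

We have $\delta(f_i')=\delta(f_i)(1+o(1))$, and $f_i'=f_i$ at the zeros of this function. Since $\delta$ vanishes on $\Sing X$, the map $f_i'$ also has image in $X_\reg$. We replace $f_i$ by $f_i'$.

\emph{Step 3: a lower bound for the dimension.} Fix a large $i$. Let $t_k$ be the zeros of the Jacobian of $x$ along $f_i$, and $\rho_k$ their orders. Since $\Delta\ge0$, we have $\sum\rho_k\le\rho$. Choose a small closed disc $U_k$ around $t_k$, in the coordinate $u$, that is mapped into a chart of $X_\reg$. Composition with $x$ is then a holomorphic map between open sets in the Banach space of $\bC^n$-valued functions on $U_k$. Its derivative at $f_i$ is injective, with cokernel of dimension $\rho_k$. So the maps near $x\circ f_i|_{U_k}$ that lift to maps near $f_i|_{U_k}$ form a submanifold of codimension $\rho_k$. Away from the $t_k$, nearby maps lift uniquely. Thus, near $f_i$, the set $W$ contains the zero set of at most $\rho$ holomorphic functions on $\bC\times P_L$ that vanish at $f_i$.

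It follows that the germ $W$ has an irreducible component $W'$ of dimension at least $1+2nL-\rho$ containing an annulus in $X_\reg$. The maps that meet $\Sing X$ form an analytic subset of $W'$, because the boundaries stay away from $\Sing X$. So annuli in $X_\reg$ are dense in $W'$.

Let $f\in W'\cap\{\eps=0\}$. A small loop around a smooth point of $C_0$ is a limit of loops bounding discs in $X_\reg$, so it has trivial monodromy. Hence a small loop around the node on the $u$-branch has the same monodromy $g$ as the boundary circle. This forces $f(0)\in\pi(\widetilde X^g)$. The point $o$ is cut out set-theoretically in the germ $\pi(\widetilde X^g)$ by $s$ functions. We obtain an irreducible germ $W_0\subset W'\cap\{\eps=0\}$ at $f_0$, on which $f(0)=o$, with
\begin{equation}\label{eq-lower}
\dim W_0\ge2nL-\rho-s .
\end{equation}

Every $f\in W_0$ becomes a limit node of type $g$ when $r$ is decreased. The functions $h\circ f$ and $h\circ f_0$ have the same number of zeros. By the minimality of $f_0$, all zeros of $h\circ f$ are at the node. Therefore $f^{-1}(\Sigma)=\{0\}$.

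\emph{Step 4: an upper bound for the dimension.} Let $f$ be a general smooth point of $W_0$, with branches $\gamma$ and $\gamma'$. The family of $u$-branches lifts meromorphically to $\widehat X$. The indeterminacy locus has codimension at least two and lies in $\{0\}\times W_0$. So the lift is holomorphic for parameters near $f$, and each $B_i$ pulls back to a multiple of $\{0\}\times W_0$. A tangent vector to $W_0$ at $f$ therefore gives a section of $T_{\widehat X}(-\log B)$ along the lift of $\gamma$. The same holds for $\gamma'$.

Let $\mathcal S,\mathcal S'\subset\cO^n$ be the images of $dx:T_{\widehat X}(-\log B)\to\cO^n$ along the two lifts. The determinant of this map has divisor $\frac1e\nu^*\mathrm{div}(J)+\sum A(B_i)B_i$. So the colengths of $\mathcal S$ and $\mathcal S'$ add up to $\rho+A(\gamma)+A(\gamma')$.

Let $Q$ be the image of $(\bC[u,v]/(uv))^n$ in $\cO^n/\mathcal S\oplus\cO^n/\mathcal S'$. Agreement at the node imposes $n$ conditions, so
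\[
\dim Q\ge\rho+A(\gamma)+A(\gamma')-n .
\]
The $\bC[w]$-module $Q$ is generated by the image of $P_1$. Hence the images of $P_1\subset P_2\subset\cdots$ increase strictly until they fill $Q$. The tangent space $T_fW_0\subset P_L$ maps to zero in $Q$, so
\[
\dim W_0\le2nL-\min\{L,\ \rho+A(\gamma)+A(\gamma')-n\}.
\]
Since $L>\rho+s$, comparison with \eqref{eq-lower} gives $A(\gamma)+A(\gamma')\le n+s$. We conclude by \eqref{eq-arc}.
\end{proof}

It remains to construct limit nodes. The difficulty is to keep the annuli away from $\Sing X$, and this is where orbifold curves enter.

An \emph{orbifold pair} $(V,\Theta)$ is a normal quasi-projective variety with a divisor $\Theta=\sum(1-1/m_k)D_k$, where $m_k\ge2$ are integers. Let $V^\circ$ be the locus where $V$ is smooth and $\sum D_k$ is snc. Let $\cV\to V^\circ$ be the root stack of order $m_k$ along each $D_k$; it is smooth. A holomorphic map from a connected manifold to $V$ is \emph{admissible} if its image lies in $V^\circ$ but not in $\Supp\Theta$, and each $D_k$ pulls back to a divisor divisible by $m_k$. Such a map lifts to $\cV$.

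A \emph{free rational curve} is a nonconstant admissible map from $\bP^1$ along which $T\cV$ is nef. A \emph{test curve} is either a free rational curve or an admissible map from a neighborhood of a compact annulus in $\bC$. The neighborhood may be shrunk at any time. We use two standard facts.
\begin{enumerate}
\item[(a)] Every test curve belongs to an admissible family $\Phi(t,\lambda)$ over a ball such that each $\Phi(t,\cdot)$ is a submersion to $\cV$. A general member avoids any given closed subset of codimension two, and meets each $D_k$ with order exactly $m_k$.
\item[(b)] A nonconstant admissible map from $\bP^1$ through a very general point is free.
\end{enumerate}
For $\bP^1$, (a) is the smoothness of the space of maps and of its evaluation at a free curve, and (b) follows from generic smoothness. For an annulus, write $\cV$ as the quotient of a smooth quasi-affine variety $M$ by a torus, using the tautological root bundles and an ample line bundle. Line bundles on an open Riemann surface are trivial, so the map lifts to $M$. To get (a), compose it with the flows of finitely many vector fields that generate $TM$.

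\begin{prop}\label{prop-fano}
A projective klt orbifold pair $(V,\Theta)$ of positive dimension with $-(K_V+\Theta)$ ample has a free rational curve.
\end{prop}

\begin{prop}\label{prop-move}
Let $(V,\Theta)$ be a klt orbifold pair, and let $Y\to V$ be a projective log resolution with exceptional divisors $E_1,\dots,E_l$. There are integers $N_j\ge2$ with the following property. Every test curve of $(Y,\Theta+\sum(1-1/N_j)E_j)$, composed with $Y\to V$, is a uniform limit of test curves of $(V,\Theta)$ with the same source.
\end{prop}

Here and below, strict transforms keep their names. The question of rational curves in the smooth locus of a log Fano variety was settled for surfaces by Keel and McKernan \cite{KM99}; see \cite{LT26} for the conjecture in higher dimension and its relation with orbifold curves. We prove the two propositions together by induction on dimension. Both use the following gluing lemma, a variant of Kodaira's stability theorem for a rational curve with trivial normal bundle.

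\begin{lem}\label{lem-glue}
Let $C\subset\bP^1$ be open, let $\Lambda$ be a ball about $0$ in $\bC^{\dim V}$, and let $\Phi:C\times\Lambda\to V$ be holomorphic. Let $U_1,\dots,U_k\subset C$ be disjoint closed round discs. Assume that for $t\in\partial U_i$ the map $\Phi(t,\cdot)$ is a local biholomorphism at $0$. Let $\Psi_{i,\eps}$ be holomorphic maps from a fixed neighborhood of $U_i\times\{0\}$ to $V$ that converge to $\Phi$ uniformly near $\partial U_i\times\{0\}$ as $\eps\to0$.

Then for small $\eps$ and small $\kappa\in\Lambda$ there is a holomorphic map $f:C\to V$ with
\[
f(t)=\Psi_{i,\eps}(t,\lambda_i(t))\ \text{ on }U_i,\qquad f(t)=\Phi(t,\lambda_0(t))\ \text{ elsewhere}.
\]
The functions $\lambda_i$ are holomorphic in $(t,\kappa)$ and tend uniformly to $\kappa$ as $\eps\to0$. In particular, for fixed small $\eps$ these curves cover a nonempty Euclidean open subset of $V$.
\end{lem}

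\begin{proof}
On a thin annulus $\Omega_i$ around $\partial U_i$, define $G_i$ by $\Psi_{i,\eps}(t,\lambda)=\Phi(t,\lambda+G_i(t,\lambda))$. For $\lambda$ in a small fixed ball, $G_i$ and $\partial_\lambda G_i$ tend to zero with $\eps$. We must solve $\lambda_0-\lambda_i=G_i(t,\lambda_i)$ on each $\Omega_i$.

Given bounded holomorphic functions $\phi_i$ on the $\Omega_i$, take Laurent decompositions $\phi_i=\phi_i^++\phi_i^-$, with $\phi_i^+$ holomorphic inside and $\phi_i^-$ outside. Put $R_0(\phi)=\sum_j\phi_j^-$ and $R_i(\phi)=\sum_{j\ne i}\phi_j^--\phi_i^+$. These operators are bounded, and $R_0(\phi)-R_i(\phi)=\phi_i$. So it suffices to solve $\lambda_i=\kappa+R_i\bigl((G_j(\cdot,\lambda_j))_j\bigr)$ for $0\le i\le k$. The contraction principle does this.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-move} in dimension $n$, given Proposition \ref{prop-fano} in smaller dimensions]
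Over $V$, the divisor $K_Y+\Theta+\sum E_j$ is $\bQ$-linearly equivalent to an exceptional divisor in which every $E_j$ has positive coefficient. By \cite[Theorem 1.8]{Bir12}, its MMP over $V$ with ample scaling terminates and contracts all the $E_j$. Number them in the order of contraction, and let $\varphi_j:Y_j\to Y_j'$ be the step that contracts $E_j$. The intermediate steps are flips, and the last model is small over $V$. Put
\[
\Theta_j=\Theta+\sum_{i>j}(1-1/N_i)E_i .
\]
All models are $\bQ$-factorial and dlt for the boundary with which we ran the MMP. Hence, whenever the $N_i$ exceed a fixed bound, $(Y_j,E_j+\Theta_j)$ is plt, and both $-(K_{Y_j}+E_j+\Theta_j)$ and $-E_j$ are $\varphi_j$-ample.

\emph{Step 1: the choice of $N_j$.} Suppose that $N_i$ is chosen for $i>j$. We use the classification of plt surface pairs and adjunction \cite[\S3.3, \S4.1]{Kol13}. Transversally to a general point of any prime divisor in $E_j$, the pair is a cyclic quotient of $(\bC^2,\{z_1=0\}+(1-1/b)\{z_2=0\})$ for some integer $b\ge1$. So there is a smooth Deligne--Mumford stack $\cY$ over an open subset of $Y_j$ with the following two properties. Away from $E_j$, it is the root stack of $(Y_j,\Theta_j)$ over its snc locus. The preimage of $E_j$ is a smooth divisor $\cE$, which is the root stack of the orbifold pair $(E_j,\Diff\Theta_j)$ outside a subset of codimension two in $E_j$.

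A connected component of a general fiber of $\varphi_j|_{E_j}$, with the restriction of $\Diff\Theta_j$, satisfies the hypotheses of Proposition \ref{prop-fano}. It has dimension less than $n$, and its normal bundle in $\cE$ is trivial. By that proposition and (a), we obtain a free rational curve $\tau:\bP^1\to\cE$ contracted by $\varphi_j$. Put $N_j=-\deg\tau^*\cO(\cE)$. This number is positive, and we make it large by composing $\tau$ with a cover of $\bP^1$. Deforming $\tau$, we find such a curve through every point of a dense open set $E_j^*\subset E_j$. We take $E_j^*$ disjoint from $\Supp\Theta_j$ and from the singular loci.

\emph{Step 2: removing one intersection with $E_j$.} Let $\Lambda$ be a ball in $\bC^n$ and $p\in E_j^*$. Let $\gamma(a,\lambda)$ be a holomorphic germ $(\bC\times\Lambda,0)\to(Y_j,p)$ with $\gamma^*E_j=N_j\{a=0\}$. We claim that there is a holomorphic germ $\Psi(a,b,\lambda)$ with values in $Y_j'$ such that
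\begin{equation}\label{eq-wedge}
\Psi(a,0,\lambda)=\varphi_j\gamma(a,\lambda),\qquad\Psi\text{ is admissible for }(Y_j',\Theta_j)\text{ where }(a,b)\ne(0,0).
\end{equation}

Let $S=\mathrm{Bl}_0\bC^2_{a,b}\times\Lambda$. Let $T\cong\bP^1$ be the exceptional curve and $\Gamma$ the strict transform of $\{b=0\}$. Choose $\tau:T\to\cE$ as in Step 1, sending $T\cap\Gamma$ to $p$. The divisors $N_j(T\times\Lambda)$ and $\cE$ define maps to $[\bC/\bC^*]$. As in logarithmic deformation theory, consider
\[
S\times_{[\bC/\bC^*]}\cY\longrightarrow S .
\]
This morphism is smooth, with relative tangent bundle $T_\cY(-\log\cE)$. The germ $\gamma$ gives a section over $\Gamma\times\Lambda$. The curve $\tau$, together with an isomorphism $\tau^*\cO(\cE)\cong\cO(N_jT)|_T$, gives a section over $T\times\{0\}$. We scale the isomorphism so that the two sections agree at the common point.

If $I$ and $I'$ are the ideals of $T\times\{0\}$ and $\Gamma\times\Lambda$, then
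\[
(I^k\cap I')/(I^{k+1}\cap I')\cong\mathrm{Sym}^k(\cO_T(1)\oplus\cO_T^n)\otimes\cO_T(-1).
\]
The bundle $\tau^*T_\cY(-\log\cE)$ is an extension of $\tau^*T\cE$ by $\cO_T$, so it is nef. Its tensor products with these sheaves therefore have no $H^1$, and the section extends to the formal neighborhood of $T\times\{0\}$. Since $\varphi_j$ contracts $\tau$, the theorem on formal functions gives a map $\widehat\Psi:\Spec\bC[[a,b,\lambda]]\to Y_j'$. It equals $\varphi_j\gamma$ modulo $b$, and has two further properties.

First, the preimage in $\cY$ of the non-snc locus of $(Y_j',\Theta_j)$ lies in $\cE$, and $\cE$ pulls back to $N_j(T\times\Lambda)$. So the pullback under $\widehat\Psi$ of the ideal of that locus contains a power of $(a,b)$.

Second, let $D$ be a component of $\Theta_j$ with coefficient $1-1/m$, and let $h$ be a local equation on $Y_j'$ of a Cartier multiple $eD$. Away from $\cE$, the divisor of $h$ on $\cY$ is divisible by $em$. So the divisor of $h(\widehat\Psi)$ is divisible by $em$. Since $\bC[[a,b,\lambda]]$ is factorial, $h(\widehat\Psi)$ is an $em$-th power.

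After writing $\widehat\Psi=\varphi_j\gamma+b\Psi_1$ in affine coordinates, the equations of $Y_j'$ and these two properties amount to a formal solution of finitely many polynomial equations with convergent coefficients. Artin's approximation theorem \cite{Art68} provides a convergent solution. This proves \eqref{eq-wedge}.

\emph{Step 3: passing through the MMP.} By (a), after an arbitrarily small deformation, test curves pass through isomorphisms in codimension one. So it suffices to approximate a test curve of $(Y_j,\Theta_{j-1})$ by test curves of $(Y_j',\Theta_j)$.

By (a) we may assume that the curve meets $E_j$ at finitely many points $t_i$, all mapping into $E_j^*$ with order $N_j$. Restrict the family in (a) to a general $n$-dimensional ball $\Lambda$ through this member. Then $\Phi(t,\cdot)$ is a local biholomorphism at $0$ for $t$ outside a discrete set, and the intersections with $E_j$ are at holomorphically varying points $t_i(\lambda)$.

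Apply Step 2 to the germs $\Phi(t_i(\lambda)+a,\lambda)$ to get germs $\Psi_i$. Then apply Lemma \ref{lem-glue} to $\varphi_j\Phi$, to small discs around the $t_i$, and to the maps $\Psi_i(t-t_i(\lambda),\eps,\lambda)$. For small $\eps\ne0$ the resulting curves are admissible for $(Y_j',\Theta_j)$. They converge uniformly to the given curve as $(\eps,\kappa)\to0$. If the source is $\bP^1$, they are free for very general $\kappa$, by (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-fano} in dimension $n$, given Proposition \ref{prop-move} in dimension $n$]
We use the following theorem of \cite{JLR25}. For every complex klt Fano variety $V'$ there is a map $f:C\to V'_\reg$ from a smooth projective curve such that every nonzero quotient bundle of $f^*TV'$ has slope at least $2g(C)+1$. In particular $H^1(C,f^*TV'(-p-q))=0$ for all $p,q\in C$.

\emph{Step 1: curves of higher genus.} Let $R=\bigoplus_{j\ge0}H^0(V,\lfloor-j(K_V+\Theta)\rfloor)$. The orbifold cone $\Spec R$ is klt. Outside codimension two it is smooth and its quotient stack by $\bC^*$ is $\cV$ (see \cite{Kol04}). Give two new variables $z_1,z_2$ degree one. The action of $\bC^*$ on $\Spec R[z_1,z_2]$ is free in codimension one, so $V'=\mathrm{Proj}\,R[z_1,z_2]$ is a klt Fano variety. Outside codimension two it has a smooth morphism to $\cV$.

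Apply the quoted theorem to $V'$, and fix distinct points $p,q\in C$. General deformations of $f$ give an irreducible family $\mathcal H$ of admissible maps $C\to V$ whose evaluation at $(p,q)$ dominates $V\times V$.

\emph{Step 2: bend-and-break.} Let $K$ be an algebraic closure of $\bC(V)$, and let $\eta\in V(K)$ be the generic point. Choose a curve in $\mathcal H_K$ along which the image of $p$ is $\eta$ and the image of $q$ varies. Let $T$ be its smooth projective model. The rational map $C_K\times T\dashrightarrow V_K$ contracts $\{p\}\times T$. By the rigidity lemma it is undefined at some point $(p,t_0)$. On a resolution of this map, the exceptional fiber over $(p,t_0)$ maps onto a connected curve through $\eta$. So one of its components maps onto a rational curve through $\eta$.

This component defines a residually transcendental extension of the valuation at $t_0$. After a finite base change, such an extension is a Gauss valuation. Explicitly, let $t$ be a local coordinate at $p$, and let $\eps$ be a suitable root of a local parameter at $t_0$. There is a substitution
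\[
t=\beta(\eps)+\eps^kz,\qquad\beta\in\eps K[\eps],\quad k\ge1,
\]
under which the $z$-line $\{\eps=0\}$ dominates the component. We get a nonconstant map $\Phi:\bP^1_K\to V_K$ through $\eta$. After translating $z$, it takes the value $\eta$ at $z=0$ or at $z=\infty$.

These data are defined over a finite extension of $\bC(V)$. Spread them out, and restrict to a small ball $\Lambda$ about a general point $0$ of the parameter space, which is \'etale over $V$ there. We obtain $\Phi:\bP^1\times\Lambda\to V$ such that $\Phi(z,\cdot)$ is a local biholomorphism at $0$ for one value of $z$, and hence for all but finitely many. The substitution also gives maps $\Psi_\eps(z,\lambda)$. On any fixed disc in the $z$-plane they are admissible for small $\eps\ne0$, since they come from $\mathcal H$. Near $\lambda=0$ they converge to $\Phi$, away from finitely many values of $z$.

\emph{Step 3: gluing.} Since $0$ is general, the preimage under $\Phi$ of $(V\setminus V^\circ)\cup\Supp\Theta$ is a disjoint union of sections over $\Lambda$, each equal to or disjoint from $\{z=\infty\}$. Choose a large disc $U$ in the $z$-plane that contains the finite ones. Apply Lemma \ref{lem-glue} to $\Phi$, $U$ and $\Psi_\eps$. We get nonconstant maps $\bP^1\to V$ that are admissible on $\bP^1\setminus\{\infty\}$ and cover an open subset of $V$.

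Let $Y\to V$ be a log resolution that is an isomorphism over $V^\circ$, and take the $N_j$ from Proposition \ref{prop-move}. Lift our curves to $Y$ and compose with $z\mapsto z^N$, where $N$ is divisible by all $N_j$ and $m_k$. The resulting curves are admissible for $(Y,\Theta+\sum(1-1/N_j)E_j)$. By (b) one of them is free. Proposition \ref{prop-move} now gives a free rational curve of $(V,\Theta)$.
\end{proof}

Proposition \ref{prop-move} is trivial in dimension one, so both propositions hold in all dimensions.

\begin{proof}[Proof of Theorem \ref{thm-main}]
We first find a disc with monodromy $g$. Let $\mu:Z\to\widetilde X$ be a projective equivariant resolution whose reduced fiber $F$ over $\tilde o$ is an snc divisor. The pair $(\widetilde X,\pi^*\Delta)$ is klt, so $\widetilde X$ has rational singularities. The map $H^i(F,\bC)\to H^i(F,\cO_F)$ is surjective by Hodge theory, and it factors through the analytic stalk $(R^i\mu_*\cO_Z)_{\tilde o}$. Thus $H^i(F,\cO_F)=0$ for $i>0$. The holomorphic Lefschetz number of $g$ on the connected scheme $F$ is therefore $1$, and $g$ has a fixed point on $F$ by \cite{BFQ79}.

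In suitable coordinates at this point, $g$ is diagonal with eigenvalues $e^{2\pi\sqrt{-1}b_j}$, where $b_j\in\bQ\cap(0,1]$. For general small $c_j$, the multivalued disc $t\mapsto(c_jt^{b_j})_j$ descends to a holomorphic disc $\gamma$ in $X$. After shrinking, $\gamma(0)=o$, $\gamma^{-1}(\Sigma)=\{0\}$, and the monodromy is $g$.

Let $X'\to X$ be a small $\bQ$-factorialization \cite{BCHM10}. Then $X'$ is klt. Apply Proposition \ref{prop-move} to $(X',0)$ and a log resolution $Y\to X'$ that is an isomorphism over $X_\reg$. Let $N\ge2$ be a common multiple of the $N_j$. For $\zeta\ne0$, consider on $C_{\zeta^N}$ the function
\[
\psi_\zeta=\frac{(u+\zeta^{N-1})^N}{u^{N-1}}=u+\sum_{i=1}^N\binom Ni\zeta^{N-i}v^{i-1}.
\]
Its only zero has order $N$. So, for small $r$ and $\zeta$, the lift of $\gamma\circ\psi_\zeta$ is a test curve of $(Y,\sum(1-1/N_j)E_j)$. The preimage of $\Sing X$ has codimension at least two in $X'$. By Proposition \ref{prop-move} and (a), the map $\gamma\circ\psi_\zeta$ is a uniform limit of maps $C_{\zeta^N}\to X_\reg$.

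As $\zeta\to0$, the function $\psi_\zeta$ tends to $u+v^{N-1}$. A diagonal sequence shows that $\gamma(u+v^{N-1})$ is a limit node of type $g$. Proposition \ref{prop-count} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-divisor}]
Suppose first that $D$ is $\bQ$-Cartier, and let $\pi$ be its index one cover. Its group is nontrivial and acts freely over the Cartier locus of $D$. So for $g\ne1$,
\begin{equation}\label{eq-cyclic}
2\mld(o;X,\Delta)\le\mld_g+\mld_{g^{-1}}\le n+s .
\end{equation}

Now suppose that $D$ is not $\bQ$-Cartier at $o$. By \cite{BCHM10}, $Z=\Spec\bigoplus_{j\in\bZ}\cO_X(jD)$ is a normal variety of dimension $n+1$. Outside codimension two it is a $\bC^*$-torsor over $X_\reg$. Its fixed locus maps bijectively onto the non-$\bQ$-Cartier locus of $D$. So it contains a point over $o$, and has dimension at most $s$ there. For a large prime $\ell$, the subgroup $\mu_\ell\subset\bC^*$ has the same fixed locus. Let $X^\sharp=Z/\mu_\ell$, let $o^\sharp$ be the image of the fixed point over $o$, and let $\Delta^\sharp$ be the closure of the pullback of $\Delta|_{X_\reg}$.

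The variety $X^\sharp$ is again a $\bC^*$-torsor over $X_\reg$ outside codimension two. Let $t$ be a rational fiber coordinate. Wedging with $dt/t$ identifies $K_{X^\sharp}+\Delta^\sharp$ with the pullback of $K_X+\Delta$. Hence, for every prime divisor $E$ over $X^\sharp$,
\[
A_{X^\sharp,\Delta^\sharp}(E)=A_0(E)+\sum_iA(B_i)\,\mathrm{ord}_E(B_i),
\]
where $A_0\ge0$ is the log discrepancy for the snc pair $(\widehat X\times\bP^1,\ B\times\bP^1+\widehat X\times\{0,\infty\})$. The right side vanishes only for $\widehat X\times\{0\}$ and $\widehat X\times\{\infty\}$. These have no center on $X^\sharp$, which has functions of both positive and negative weight. So $(X^\sharp,\Delta^\sharp)$ is klt.

If $E$ has center $o^\sharp$, then $\mathrm{ord}_E(B_i)\ge1$ for some $B_i$ over $o$. Thus $\mld(o^\sharp;X^\sharp,\Delta^\sharp)\ge\mld(o;X,\Delta)$. Theorem \ref{thm-main} for $Z\to X^\sharp$ gives $2\mld(o;X,\Delta)\le n+1+s$. This proves (1).

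For (2), put $d=n+s$ and take the index one cover of $K_X$. If $\sigma$ generates $\cO(mK_X)$, then the monodromy of $\sigma^{1/m}$ around $E$ is $e^{2\pi\sqrt{-1}A(E)}$. So $g\mapsto\mld_g$ induces a bijection $G\to\frac1m\bZ/\bZ$. By hypothesis every $\mld_g$ exceeds $\frac{d-1}2$. Then \eqref{eq-cyclic} gives
\[
\tfrac{d-1}2<\mld_g<\tfrac{d+1}2\qquad(g\ne1).
\]
If $d$ is odd, these numbers must be $\frac{d-1}2+\frac jm$ for $0<j<m$, while the integer $\mld_1$ is at least $\frac{d+1}2$. The minimum is $\frac{d-1}2+\frac1m$. If $d$ is even, the interval contains no number congruent to $\frac12$ modulo $\bZ$, so $m$ is odd. The least of the $\mld_g$ with $g\ne1$ is then $\frac{d-1}2+\frac1{2m}$, which is less than $\frac d2\le\mld_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-isolated}]
The fundamental group of the link is finite \cite{Bra21}. After an \'etale base change, its universal cover extends to a cover $\pi$ as in the introduction, on which every $g\ne1$ fixes only $\tilde o$. So (1) follows from Theorem \ref{thm-main}.

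Theorem \ref{thm-divisor} with $s=0$ gives (3), and gives the bound $\frac{n+1}2$ in (2). For even $n$ this improves to $\frac n2$: either $m=1$ and the mld is an integer, or $m>1$ and \eqref{eq-cyclic} applies. When $m=1$ the mld is an integer at most $n$, so no values other than those listed can occur. The next example shows that all of them do.
\end{proof}

\begin{exmp}\label{ex-sharp}
The cone over a smooth hypersurface of degree $n+1-a$ in $\bP^n$ has mld $a$, for each integer $1\le a\le n$. The cyclic quotients
\[
\tfrac1m(1,-1,\dots,1,-1,1)\quad(n\text{ odd}),\qquad\tfrac1m(1,-1,\dots,1,-1,1,-2)\quad(n\text{ even},\ m\text{ odd})
\]
with $m>1$ are isolated of index $m$. Their least nonzero ages are $\frac{n-1}2+\frac1m$ and $\frac{n-1}2+\frac1{2m}$. The quotient $\bC^n/\{\pm1\}$ has mld $\frac n2$, is not factorial, and has link $\mathbb{RP}^{2n-1}$. For $n=2k+1$, the Segre cone over $\bP^k\times\bP^k$ is not $\bQ$-factorial and has mld $\frac{n+1}2$. All of these are isolated Fano cones. Products of the last two with affine spaces attain the bounds in Theorem \ref{thm-divisor}(1).
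\end{exmp}

\begin{exmp}\label{ex-lc}
This example follows the use of virtually free actions in \cite{NS26}. Let $C\to C'$ be an \'etale double cover of elliptic curves. Let $S$ be the cone over $C$ for an ample line bundle pulled back from $C'$. Let $X$ be the quotient of $S\times\bC^{n-2}$ by the covering involution, acting by $-1$ on the second factor. There is a single fixed point, so $X$ has a $\bQ$-Cartier Weil divisor that fails to be Cartier only at its image $o$. The involution acts freely on the natural resolution of $S\times\bC^{n-2}$. It follows that $X$ is log canonical with $\mld(o,X)=n-2$. This exceeds both bounds of Theorem \ref{thm-divisor}(1) when $n\ge6$.
\end{exmp}

Our results give the values of the mld, but do not describe the singularities that attain them. The natural next statement is the following well-known expectation, which we do not prove.

\begin{conj}
A Gorenstein canonical singularity of dimension $n$ with $\mld(o,X)=n-1$ is compound Du Val.
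\end{conj}

For $n=3$ this follows from Reid's work \cite{Rei83}. A proof in general has to produce functions on $X$ of low vanishing order, which our dimension count does not do.

\section{Relation with Reeb orbits of Fano cones}

We finish by translating Theorem \ref{thm-main} into the setting of \cite{LZ25}. Let $X=C(\cY,\mathcal L)$ be an isolated Fano cone with $-K_\cY=r\mathcal L$, and let $M$ be its link. The Reeb flow is the circle action on $M$. For a closed orbit $\alpha$ of period $\vartheta$ through $p$, meaning that $e^{2\pi\sqrt{-1}\vartheta}p=p$, put
\[
d(\alpha)=r\vartheta+\age\bigl(e^{-2\pi\sqrt{-1}\vartheta}\text{ on }T_pX\bigr).
\]
The formula for the mld used in \cite{LZ25} reads $\mld(o,X)=\min_\alpha d(\alpha)$. So their theorem provides one orbit with $d(\alpha)\le n$. We obtain orbits in prescribed homotopy classes, with the same bound for a sum of two terms.

\begin{prop}
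For every $g\ne1$ in $\pi_1(M)$ there are closed Reeb orbits $\alpha$ and $\alpha'$, in the free homotopy classes of $g$ and $g^{-1}$, with $d(\alpha)+d(\alpha')\le n$.
\end{prop}

\begin{proof}
Let $(E,k)$ compute $\mld_g$ for the universal cover. Near a general point of the center of $E$, the total space of $\mathcal L^{-1}$ is $\bC\times\bC^{n-1}/\frac1\ell(1,b_2,\dots,b_n)$, and the circle rotates the first coordinate. Put $\nu_j=k\,\mathrm{ord}_E(x_j)$. Then $\nu_1>0$, $\nu_j\ge0$, and $\nu_j\equiv\nu_1b_j$ modulo $\bZ$. The zero section has log discrepancy $r$ and the toric boundary is log canonical, so
\[
kA(E)\ge r\nu_1+\sum_{j\ge2}\nu_j\ge r\nu_1+\sum_{j\ge2}\{\nu_1b_j\}=d(\alpha).
\]
Here $\alpha$ is the orbit of period $\nu_1$ over the center of the chart. Scaling $x_2,\dots,x_n$ to zero shows that the $k$-fold loop around $E$ is freely homotopic to $\alpha$. The same argument for $g^{-1}$ gives $\alpha'$, and Theorem \ref{thm-main} gives the inequality.
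\end{proof}

\end{document}
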